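# A Hille–Yosida–Kōmura theorem in Wasserstein space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous contraction semigroup on the Wasserstein space $\mathcal P_2(H)$ of a separable Hilbert space is generated by a unique maximal dissipative probability vector field. This field is densely defined, and the implicit Euler scheme converges to the semigroup with order $1/2$. We characterize generators by a range condition. Minty's theorem, which makes that condition automatic in Hilbert spaces, fails in $\mathcal P_2(\mathbb R^d)$ for $d\ge2$. We show that it holds if dissipativity is tested on finite weighted graphs instead of pairs of points. This gives a bijection between contraction semigroups on $\mathcal P_2(\mathbb R^d)$ and densely defined fields that are maximal for the stronger test.

## 1. Introduction

In a Hilbert space, contraction semigroups on closed convex sets correspond bijectively to maximal dissipative operators [Br]. One direction rests on Minty's theorem [Mi]: maximality makes the implicit Euler scheme solvable. The other rests on Kōmura's theorem [Ko, CP]: every contraction semigroup has a densely defined generator. Cavagnari, Savaré and Sodini [CSS1, CSS2, CSS3] set out to build the theory of dissipative operators on the Wasserstein space. We prove both directions of the correspondence in their framework.

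### Setting

Let $H$ be a separable real Hilbert space, $\mathcal P=\mathcal P_2(H)$ and $W=W_2$. For random variables, $\langle X,Y\rangle$ and $\|X\|$ are the $L^2$ product and norm. Put $\|\mu\|=W(\mu,\delta_0)$. A pair $(X,Y)$ is *optimal* if $\|X-Y\|=W(\operatorname{law}X,\operatorname{law}Y)$.

A *vector* is a measure $\Phi=\operatorname{law}(X,V)\in\mathcal P_2(H\times H)$. We write
$$|\Phi|=\|V\|,\qquad \Phi(s)=\operatorname{law}(X+sV),\qquad [\Phi,y]=\frac12\frac{d}{ds}\Big|_{s=0+}W^2(\Phi(s),y),$$
and call $\Phi(0)$ the *base* of $\Phi$. A *field* $F$ is a set of vectors, and $\operatorname{dom}F$ is the set of their bases. Fields are the multivalued probability vector fields of [CSS1], from which we take the next two definitions.

A field $F$ is *dissipative* if
$$W^2(\Phi(s),\Psi(s))\le W^2(\Phi(0),\Psi(0))+o(s)\quad\text{as }s\downarrow0,\qquad\text{for all }\Phi,\Psi\in F.$$
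A continuous curve $(y_t)_{t\ge0}$ in $\mathcal P$ is a *solution* of $F$ if, for every $\Phi\in F$,
$$W^2(y_b,\Phi(0))-W^2(y_a,\Phi(0))\le-2\int_a^b[\Phi,y_t]\,dt\qquad(0\le a\le b).\tag{EVI}$$

A *contraction semigroup* $S$ on a closed set $C\subset\mathcal P$ is a semigroup of nonexpansive (1-Lipschitz) maps $S_t:C\to C$ with $S_0=\mathrm{id}$ and continuous orbits. A field $F$ *generates* $S$ if $\overline{\operatorname{dom}F}=C$ and each orbit is the only solution of $F$ with its initial value. The *generator* $F_S$ is the set of all vectors based in $C$ for which every orbit satisfies (EVI). A priori it could be empty.

A *retract* is the range of a nonexpansive retraction of $\mathcal P$. Examples are $\mathcal P$ itself and, for closed convex $K\subset H$, the sets $\mathcal P_2(K)$ and $\{\delta_x:x\in K\}$. By a recent theorem of Han and Zhu [HZ], the set of densities bounded by a given constant in $\mathcal P_2(\mathbb R^d)$ is another.

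### Previous results

* Gradient flows of functionals that are convex along generalized geodesics form contraction semigroups [AGS].
* A dissipative field generates a semigroup when its explicit Euler scheme is stable, for instance when it is everywhere defined and locally bounded [CSS1]. The authors note that local boundedness is not automatic, and that in general "it is not at all clear how to solve the Implicit Euler scheme".
* A field is *totally dissipative* if $\langle V-V',X-X'\rangle\le0$ for every coupling of any two of its vectors. The invariant extension theorem of [CSS2] yields a complete theory for these fields [CSS3]. Their flows send Dirac masses to Dirac masses, which excludes diffusion and jumps.
* Conger, Hoffmann and Savaré [CHS] solve an implicit scheme for dissipative bifunctions, under a convexity hypothesis modelled on generalized geodesics.

These are all sufficient conditions for generation. When $\dim H\ge2$, we know of no earlier necessary and sufficient condition, and of no earlier form of Kōmura's theorem on $\mathcal P$.

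### New results

A *$\tau$-step from $\nu$* is a vector $\Phi=\operatorname{law}(X,(X-Y)/\tau)$ with $(X,Y)$ optimal and $Y\sim\nu$. It satisfies
$$\Phi(-\tau)=\nu,\qquad W(\Phi(0),\nu)=\tau|\Phi|,\qquad W(\Phi(-h),\nu)\le(\tau-h)|\Phi|\quad(0\le h\le\tau).$$
If $\Phi\in F$, this is one step of the implicit Euler scheme. Our range condition is the following.

> **(R)** For every $\Psi\in F$ and $\tau>0$, the field $F$ contains a $\tau$-step $\Phi$ from $\Psi(0)$ with $W^2(\Phi(0),\Psi(\tau))\le\tau^2(|\Psi|^2-|\Phi|^2)$.

For an operator on a Hilbert space this inequality follows from dissipativity, so (R) becomes the usual range condition.

**Theorem 1 (every semigroup has a generator).** Let $S$ be a contraction semigroup on a retract $C$.

1. Let $\mu\in C$, $t>0$ and $\omega=\sup_{s\le t}W(S_s\mu,\mu)$. There is $\Phi\in F_S$ with
$$W(\Phi(0),\mu)\le8\omega,\qquad t|\Phi|\le8\omega .$$
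In particular, $\operatorname{dom}F_S$ is dense in $C$.
2. $F_S$ satisfies (R) and generates $S$. It is maximal among dissipative fields based in $C$, and it is the only such maximal field that generates $S$.
3. For $\mu\in C$ the following are equivalent: $\mu\in\operatorname{dom}F_S$; the orbit of $\mu$ is Lipschitz; there is a vector $\Phi$ with $W(S_h\mu,\Phi(h))=o(h)$. Every such right derivative $\Phi$ belongs to $F_S$.

Part 1 is optimal up to the constant, because $\omega\le2W(\Phi(0),\mu)+t|\Phi|$ for every $\Phi\in F_S$ by (2.4) below.

By [AGS, Theorem 8.3.1 and Proposition 8.4.6], a Lipschitz curve solves $\partial_t\mu_t+\nabla\cdot(\mu_tv_t)=0$ and has derivative $(\mathrm{id},v_t)_\#\mu_t$ at almost every time. So, on a dense invariant set of initial data, every contraction semigroup is a continuity equation driven by a dissipative field. This includes jump dynamics, such as square-integrable Lévy processes and the Boltzmann equation for Maxwellian molecules, which is contractive by Tanaka's theorem [Ta].

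**Theorem 2 (Hille–Yosida).** A dissipative field $F$ satisfying (R) generates a contraction semigroup $S$. If $\Phi_0,\Phi_1,\dots\in F$ are obtained by iterating (R), then
$$W(\Phi_n(0),S_{n\tau}\Phi_0(0))\le4\tau\sqrt n\,|\Phi_0|.$$
For each retract $C$, the map $S\mapsto F_S$ is a bijection from the contraction semigroups on $C$ onto the fields that have dense domain in $C$, are maximal among dissipative fields based in $C$, and satisfy (R).

To remove (R), we test dissipativity on graphs. A *network* consists of weights $a_{ij},b_{jl}\ge0$, where $i\le n$ and $j,l\le k$. For $\nu\in\mathcal P^n$ and $z\in\mathcal P^k$, put
$$E(\nu;z)=\sum_{i,j}a_{ij}W^2(\nu_i,z_j)+\sum_{j,l}b_{jl}W^2(z_j,z_l),\qquad E(\nu)=\inf_zE(\nu;z).$$
This is the least Dirichlet energy on a finite graph with boundary values $\nu_i$. We call $F$ *network dissipative* if, for every network and all $\Phi_1,\dots,\Phi_n\in F$,
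$$E(\Phi_1(s),\dots,\Phi_n(s))\le E(\Phi_1(0),\dots,\Phi_n(0))+o(s)\quad\text{as }s\downarrow0.$$
The network with $n=2$, $k=1$ and $a_{i1}=2$ has $E=W^2$, so such a field is dissipative. By Zorn's lemma it has a maximal network dissipative extension. Totally dissipative fields are network dissipative (Proposition 12).

**Theorem 3 (Minty).** Let $F$ be a maximal network dissipative field. If $\dim H<\infty$, or if $\operatorname{dom}F=\mathcal P$, then $F$ satisfies (R) and generates a contraction semigroup.

For $H=\mathbb R^d$, the map $S\mapsto F_S$ is a bijection from the contraction semigroups on $\mathcal P$ onto the densely defined maximal network dissipative fields. A densely defined field is contained in a generator if and only if it is network dissipative.

**Theorem 4 (pairs are not enough).** For $d\ge2$ there is a densely defined maximal dissipative field on $\mathcal P_2(\mathbb R^d)$ that has no solution from some initial measure, even for a short time.

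**Corollary 5.** For every dissipative field $F$ with $\operatorname{dom}F=\mathcal P$, there is exactly one contraction semigroup on $\mathcal P$ whose orbits solve $F$. For $H=\mathbb R^d$, such a semigroup also exists if $\operatorname{dom}F$ is the set of compactly supported measures, or the set of measures in $\mathcal P$ with bounded density.

No continuity or local boundedness is assumed in this corollary.

### Method

The Hilbert space proof of Kōmura's theorem solves $x=(1-\varepsilon)S_hx+\varepsilon x_0$. It uses two properties of convex combination with $x_0$: it is a strict contraction, and it moves points by $O(\varepsilon)$. In $\mathcal P$ these properties belong to different operations. Mixing contracts, but can move points by $\sqrt\varepsilon$. Displacement interpolation moves points by $O(\varepsilon)$, but does not contract.

We use the two in succession. Mixing produces a measure $m$ for which $W^2(\cdot,m)$ grows at a controlled rate along every orbit. Displacement towards $m$ then produces a Lipschitz orbit.

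We borrow several ideas. Lemma 6(a) is the Opial property of Naldi and Savaré [NS]. Section 3 adapts the doubling of variables in [CSS1], using Poisson weights as in Chernoff's $\sqrt n$ lemma. Lemma 10 follows the duality method for Lipschitz extension, as in [Ba]. Retracts appear as domains in Reich's Banach space theory [Re], and Wasserstein Dirichlet energies are studied in [La].

## 2. Preliminaries

We use without comment that $W^2$ is jointly convex under mixtures of measures.

### Brackets

By the gluing lemma, $W^2(\Phi(s),y)-s^2|\Phi|^2$ is an infimum of affine functions of $s$, so it is concave. Hence $[\Phi,y]$ exists, and
$$W^2(\Phi(s),y)\le W^2(\Phi(0),y)+2s[\Phi,y]+s^2|\Phi|^2\qquad(s\in\mathbb R),\tag{2.1}$$
$$2[\Phi,y]=\sup_{s>0}\Big\{\frac{W^2(\Phi(s),y)-W^2(\Phi(0),y)}s-s|\Phi|^2\Big\}.\tag{2.2}$$
In particular, $[\Phi,\cdot]$ is lower semicontinuous. The triangle inequality gives $|[\Phi,y]|\le|\Phi|\,W(\Phi(0),y)$.

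Similarly, $f(s,t)=W^2(\Phi(s),\Psi(t))-2s^2|\Phi|^2-2t^2|\Psi|^2$ is an infimum of concave functions. Thus $f(2s,0)+f(0,2s)\le2f(s,s)$. Expanding at $s=0$ shows that any two vectors of a dissipative field satisfy
$$[\Phi,\Psi(0)]+[\Psi,\Phi(0)]\le0.\tag{2.3}$$

We use Gronwall's lemma in this form: if $u\ge0$ is continuous and $u(t)\le c+2\int_0^t\beta\sqrt u$ on an interval $[0,T]$, with $\beta\ge0$, then $\sqrt{u(t)}\le\sqrt c+\int_0^t\beta$ there. It shows that (EVI) implies
$$W(y_t,\Phi(0))\le W(y_0,\Phi(0))+t|\Phi|.\tag{2.4}$$

### Weak convergence

For measures on $H$ or $H\times H$, write $\mu_n\rightharpoonup\mu$ if $\sup\|\mu_n\|<\infty$ and the images under every bounded linear map of finite rank converge narrowly. Bounded sequences have weakly convergent subsequences, bounded linear maps preserve weak convergence, and $\|\mu\|\le\liminf\|\mu_n\|$; see [AGS, §5.1.2] and [NS]. The convergence has *defect* $D\ge0$ if $\|\mu_n\|^2\to\|\mu\|^2+D$.

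Fix closed balls $K_n$, centred at $0$ in finite-dimensional subspaces of $H$, that increase and have dense union. Let $\Pi_n$ be the nearest-point projection onto $K_n$. Then $\Pi_{n\#}$ is nonexpansive on $\mathcal P$, and $\Pi_{n\#}y\to y$ for every $y$.

**Lemma 6.**

(a) If $\mu_n\rightharpoonup\mu$ with defect $D$, then $W^2(\mu_n,y)\to W^2(\mu,y)+D$ for all $y\in\mathcal P$.

(b) If also $\nu_n\rightharpoonup\nu$ with defect $D'$, then $\liminf W^2(\mu_n,\nu_n)\ge W^2(\mu,\nu)+(\sqrt D-\sqrt{D'})^2$. In particular, $W$ is weakly lower semicontinuous.

(c) Let $\Phi_n$ be $\tau$-steps from $\nu$ with $\sup|\Phi_n|<\infty$. Along a subsequence, there are a $\tau$-step $\Phi$ from $\nu$ and $D\ge0$ such that $\Phi_n(s)\rightharpoonup\Phi(s)$ with defect $(1+s/\tau)^2D$ for every $s$, and
$$\liminf[\Phi_n,y]\ge[\Phi,y]+D/\tau\qquad(y\in\mathcal P).$$

*Proof.* (a) Write $W^2(\mu,y)=\|\mu\|^2+\|y\|^2-2M(\mu,y)$, where $M$ is the maximum of $\langle X,Y\rangle$ over couplings. We must show that $M(\mu_n,y)\to M(\mu,y)$. Since $M(\mu,\cdot)$ is $\|\mu\|$-Lipschitz, we may assume that $y$ is supported in some $K_j$. Then $M(\mu,y)$ is a $W_1$-Lipschitz function of the projection of $\mu$ onto the span of $K_j$. These projections converge in $W_1$.

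(b) Take optimal pairs $(X_n,Y_n)$. Pass to a subsequence realizing the lower limit, along which their laws converge weakly to that of $(X,Y)$ and $\langle X_n,Y_n\rangle$ converges. The quadratic form $q(a,b)=\lim\|aX_n+bY_n\|^2-\|aX+bY\|^2$ is nonnegative, with $q(1,0)=D$ and $q(0,1)=D'$. Hence $q(1,-1)\ge(\sqrt D-\sqrt{D'})^2$.

(c) Pass to a subsequence along which the defining pairs $(X_n,Y_n)$ converge weakly in law to $(X,Y)$, with $X_n$ having defect $D$. For each $j$ we have $\langle X_n,\Pi_jY_n\rangle\to\langle X,\Pi_jY\rangle$. As all $Y_n$ have law $\nu$, it follows that $\langle X_n,Y_n\rangle\to\langle X,Y\rangle$. So $aX_n+bY_n$ has defect $a^2D$.

Together with (a), this gives $\|X-Y\|^2+D=W^2(\operatorname{law}X,\nu)+D$, so $(X,Y)$ is optimal. For the last claim, use (2.2) for $\Phi_n$ with a fixed $s$, pass to the limit by (a), and let $s\downarrow0$. ∎

### Networks

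The function $E$ is jointly convex under mixtures, and $\sqrt E$ is Lipschitz. The infimum defining it is attained. Indeed, set $z_j=\delta_0$ at each vertex not joined to some $\nu_i$ by edges of positive weight. The other $z_j$ are bounded in terms of the energy and $\nu$, so Lemma 6(b) applies.

For vectors $\Phi_1,\dots,\Phi_n$, write $\vec\Phi(s)=(\Phi_i(s))_i$ and $Q=\sum a_{ij}|\Phi_i|^2$. The function $E(\vec\Phi(s))-s^2Q$ is an infimum of concave functions, so it is concave on $\mathbb R$. Network dissipativity is therefore equivalent to
$$E(\vec\Phi(s))\le E(\vec\Phi(0))+s^2Q\qquad\text{for all }s\ge0.\tag{2.5}$$

### Approximate resolvents

**Lemma 7.** Let $T:\mathcal P\to\mathcal P$ be nonexpansive, $\nu\in\mathcal P$ and $0<h<\tau$. There is a $\tau$-step $\Phi$ from $\nu$ with $T\Phi(-h)=\Phi(0)$.

*Proof.* Put $\varepsilon=h/\tau$. For $\gamma=\operatorname{law}(X,Y)$, let $\ell(\gamma)=\operatorname{law}((1-\varepsilon)X+\varepsilon Y)$. We need an optimal pair with $Y\sim\nu$ and $X\sim T\ell(\gamma)$.

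The probability measures on $K_n\times H$ with second marginal $\nu$ form a narrowly compact convex set, on which narrow convergence implies $W_2$-convergence. Send each $\gamma$ in this set to the set of optimal couplings of $\Pi_{n\#}T\ell(\gamma)$ and $\nu$. This correspondence has nonempty convex values and closed graph. The Kakutani–Fan–Glicksberg theorem gives a fixed point $\gamma_n=\operatorname{law}(X_n,Y_n)$.

The sequence is bounded, since $\|X_n\|\le\|T\delta_0\|+(1-\varepsilon)\|X_n\|+\varepsilon\|\nu\|$. By Lemma 6(c), a subsequence converges weakly to an optimal $\gamma=\operatorname{law}(X,Y)$, where $X_n$ has defect $D$ and $\ell(\gamma_n)$ has defect $(1-\varepsilon)^2D$. We have
$$W(\operatorname{law}X_n,\Pi_{n\#}T\ell(\gamma))\le W(\ell(\gamma_n),\ell(\gamma)).$$
In the limit, $W^2(\operatorname{law}X,T\ell(\gamma))+D\le(1-\varepsilon)^2D$. Hence $X\sim T\ell(\gamma)$. ∎

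## 3. Generation under the range condition

Let $F$ be dissipative and satisfy (R). We prove the first two assertions of Theorem 2, together with the following fact.

> **(M)** If a vector $\Psi$ satisfies (2.3) for every $\Phi\in F$, then all orbits satisfy (EVI) for $\Psi$.

**The scheme.** Fix $\Phi_0\in F$ and $\tau>0$, and iterate (R). Put
$$L=|\Phi_0|,\qquad \mu_n=\Phi_n(0),\qquad e_n=(|\Phi_n|^2-|\Phi_{n+1}|^2)^{1/2}.$$
Then $|\Phi_n|\le L$, $\sum e_n^2\le L^2$ and $W(\mu_{n+1},\mu_n)\le\tau L$. For any $y$, (R) gives $W(\mu_{n+1},y)\le W(\Phi_n(\tau),y)+\tau e_n$. Square this, and use (2.1) and $W(\Phi_n(\tau),y)\le W(\mu_n,y)+\tau L$. The result is
$$\frac{W^2(\mu_{n+1},y)-W^2(\mu_n,y)}\tau\le2[\Phi_n,y]+2e_nW(\mu_n,y)+4\tau L^2.\tag{3.1}$$

Let $N_t$ be a Poisson process of rate $1/\tau$. For $f$ of polynomial growth,
$$\frac d{dt}\mathbb Ef(N_t)=\frac1\tau\mathbb E[f(N_t+1)-f(N_t)].$$
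Put $\beta(t)=(\mathbb Ee_{N_t}^2)^{1/2}$. Since $\int_0^\infty\mathbb P(N_t=n)\,dt=\tau$ and $N_t$ has mean and variance $t/\tau$,
$$\int_0^t\beta\le L\sqrt{\tau t},\qquad\big(\mathbb EW^2(\mu_{N_t},\mu_n)\big)^{1/2}\le L\big(\sqrt{\tau t}+|t-n\tau|\big).\tag{3.2}$$

**Convergence.** Take a second scheme, marked by tildes, with an independent Poisson process. Let $u(t)=\mathbb EW^2(\mu_{N_t},\tilde\mu_{\tilde N_t})$. Apply (3.1) to both schemes. The two brackets have nonpositive sum by (2.3), so
$$u'\le2(\beta+\tilde\beta)\sqrt u+4\tau L^2+4\tilde\tau\tilde L^2.$$
Gronwall's lemma and (3.2) give
$$W(\mu_{\lfloor t/\tau\rfloor},\tilde\mu_{\lfloor t/\tilde\tau\rfloor})\le W(\mu_0,\tilde\mu_0)+L(4\sqrt{\tau t}+\tau)+\tilde L(4\sqrt{\tilde\tau t}+\tilde\tau).$$
So, as $\tau\to0$, the schemes converge locally uniformly to an $L$-Lipschitz curve $S_t\mu_0$ that depends only on $\mu_0$. The maps $S_t$ are nonexpansive and extend to $\overline{\operatorname{dom}F}$.

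**Proof of (M).** Take $y=\Psi(0)$ in (3.1), use $[\Phi_n,y]\le-[\Psi,\mu_n]$, multiply by $\tau$ and sum. On bounded time intervals the error terms total $O(\sqrt\tau)$, by Cauchy–Schwarz. Lower semicontinuity of $[\Psi,\cdot]$ and Fatou's lemma give (EVI) in the limit. They also extend it to initial values in $\overline{\operatorname{dom}F}$. In particular, the orbits solve $F$.

**Uniqueness and rate.** Let $y_t$ be any solution, and set
$$u(t)=\sum_n\mathbb P(N_t=n)\,W^2(\mu_n,y_t).$$
Differentiate in the sense of distributions, using (3.1) and (EVI) for each $\Phi_n$. The brackets cancel, leaving $u'\le2\beta\sqrt u+4\tau L^2$. By (3.2),
$$W(\mu_n,y_{n\tau})\le W(\mu_0,y_0)+4L\tau\sqrt n.$$
This is the stated rate. It also gives $W(S_t\mu_0,y_t)\le W(\mu_0,y_0)$, first for $\mu_0\in\operatorname{dom}F$ and then for $\mu_0$ in its closure. Uniqueness follows, and with it the semigroup law. ∎

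## 4. The generator of a semigroup

Let $S$ be a contraction semigroup on a retract $C$. We extend each $S_t$ to $\mathcal P$ by composing it with the retraction. The extended maps are nonexpansive and satisfy the semigroup law, and $S_0$ is now the retraction.

**Lemma 8.** Let $h\to0$ along a sequence. Let $\Phi_h$ be $\tau$-steps from $\nu$ with $S_h\Phi_h(-h)=\Phi_h(0)$ and $\sup|\Phi_h|<\infty$. Then there is a $\tau$-step $\Phi\in F_S$ from $\nu$ such that $W(\Phi_h(0),\Phi(0))\to0$ along a subsequence.

*Proof.* Take $\Phi$ and $D$ from Lemma 6(c), and write $\mu_h=\Phi_h(0)$ and $\mu=\Phi(0)$. Since $\mu_h\in C$, we have $W(\mu_h,S_0\mu)\le W(\mu_h,\mu)$. Lemma 6(a) then gives $\mu=S_0\mu\in C$.

For an orbit $y_t$ in $C$, contractivity and (2.1) give
$$W^2(y_{t+h},\mu_h)\le W^2(y_t,\Phi_h(-h))\le W^2(y_t,\mu_h)-2h[\Phi_h,y_t]+h^2|\Phi_h|^2.$$
Integrate over $t\in[a,b]$, divide by $h$ and let $h\to0$. By Lemma 6 and Fatou's lemma,
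$$W^2(y_b,\mu)-W^2(y_a,\mu)\le-2\int_a^b\big([\Phi,y_t]+D/\tau\big)\,dt.$$
Thus $\Phi\in F_S$. Taking $a=0$ and $y_0=\mu$ gives $bD/\tau\le|\Phi|\int_0^bW(y_t,\mu)\,dt=o(b)$. Hence $D=0$, and $\mu_h\to\mu$. ∎

The next lemma supplies a measure $\nu$ for which the required bound on $|\Phi_h|$ holds.

**Lemma 9.** Let $\mu,t,\omega$ be as in Theorem 1(1). There is $m\in\mathcal P$ with $W(m,\mu)\le4\omega$ such that, for all $y\in\mathcal P$ and all $s=2^{-j}t$, $j\in\mathbb N$,
$$W^2(S_sy,m)\le W^2(y,m)+\frac1t\int_0^sW^2(S_ry,\mu)\,dr.\tag{4.1}$$

*Proof.* Let $\varepsilon=2^{-n}$ and $h=\varepsilon t$. The mixture map $x\mapsto(1-\varepsilon)S_hx+\varepsilon\mu$ has Lipschitz constant at most $\sqrt{1-\varepsilon}$, so it has a fixed point $m_n$. By convexity and contractivity,
$$W^2(S_hy,m_n)\le(1-\varepsilon)W^2(y,m_n)+\varepsilon W^2(S_hy,\mu)\qquad(y\in\mathcal P).\tag{4.2}$$
Iterate this $2^n$ times from $y=\mu$. With $\rho=W(\mu,m_n)$ and $q=(1-\varepsilon)^{1/\varepsilon}\le\frac12$, we get
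$$W^2(S_t\mu,m_n)\le q\rho^2+(1-q)\omega^2.$$
If $\rho>4\omega$, the left side is at least $(\rho-\omega)^2>\frac9{16}\rho^2$, while the right side is at most $\frac12(\rho^2+\omega^2)<\frac{17}{32}\rho^2$. Hence $\rho\le4\omega$.

Along a subsequence, $m_n\rightharpoonup m$ with some defect, and $W(m,\mu)\le4\omega$. For $n\ge j$, iterating (4.2) gives
$$W^2(S_sy,m_n)\le W^2(y,m_n)+\frac ht\sum_{i=1}^{s/h}W^2(S_{ih}y,\mu).$$
Let $n\to\infty$. By Lemma 6(a), the same defect appears on both sides and cancels. ∎

**Proof of Theorem 1(1).** Let $\tau=t/2$, $h=2^{-j}t$ with $j\ge2$, and $\varepsilon=h/\tau$. Lemma 7 gives a $\tau$-step $\Phi_h$ from $m$ with $S_hx_h=\Phi_h(0)$, where $x_h=\Phi_h(-h)$.

Put $\rho_h=W(\Phi_h(0),m)$ and $\omega_h=\sup_{r\le h}W(S_r\mu,\mu)$. Then $W(x_h,m)\le(1-\varepsilon)\rho_h$, and $W(S_rx_h,\mu)\le\rho_h+4\omega+\omega_h$ for $r\le h$. Now (4.1), with $y=x_h$ and $s=h$, gives
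$$\rho_h^2\le(1-\varepsilon)^2\rho_h^2+\frac\varepsilon2(\rho_h+4\omega+\omega_h)^2.$$
Equivalently, $\sqrt{4-2\varepsilon}\,\rho_h\le\rho_h+4\omega+\omega_h$. Hence $\limsup\rho_h\le4\omega$.

Lemma 8 gives $\Phi\in F_S$ with $\tau|\Phi|=W(\Phi(0),m)\le4\omega$, which proves both bounds. Density follows by letting $t\downarrow0$. ∎

**Proof of Theorem 1(2).** We first show that *$F_S$ is network dissipative*. Fix a network, vectors $\Phi_i\in F_S$ and $s>0$. Put $c=E(\vec\Phi(s))-s^2Q$. For $z\in\mathcal P^k$, let
$$f(t)=E(\vec\Phi(0);S_tz_1,\dots,S_tz_k).$$
By contractivity, (EVI) and (2.1), in the sense of distributions,
$$f'(t)\le-2\sum a_{ij}[\Phi_i,S_tz_j]\le\frac{f(t)-c}s.$$
So $f(t)-c\le(f(0)-c)e^{t/s}$. As $f\ge0$, this forces $c\le f(0)$. The retraction fixes each $\Phi_i(0)$, so $f(0)\le E(\vec\Phi(0);z)$. Taking the infimum over $z$ proves (2.5).

Next we prove (R). Let $\Psi\in F_S$ have base $\nu$, and fix $\tau>0$. Take $\tau$-steps $\Phi_h$ from $\nu$ by Lemma 7 with $T=S_h$. Put $\varepsilon=h/\tau$, $x_h=\Phi_h(-h)$ and $\rho_h=W(\Phi_h(0),\nu)$. Since $W(S_0x_h,\nu)\le(1-\varepsilon)\rho_h$, (2.4) gives $\rho_h\le(1-\varepsilon)\rho_h+h|\Psi|$. Thus $\rho_h\le\tau|\Psi|$.

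Let $\Phi$ be given by Lemma 8. Then $S_rx_h\to\Phi(0)$ uniformly in $r\le h$. The (EVI) for $\Psi$ yields
$$\varepsilon(2-\varepsilon)\rho_h^2\le-2\int_0^h[\Psi,S_rx_h]\,dr.$$
Dividing by $h$ and passing to the limit gives $\tau|\Phi|^2\le-[\Psi,\Phi(0)]$. By (2.1),
$$W^2(\Psi(\tau),\Phi(0))\le\tau^2|\Phi|^2-2\tau^2|\Phi|^2+\tau^2|\Psi|^2,$$
which is (R).

By Section 3, $F_S$ generates a semigroup on $C$. This semigroup is $S$, because the orbits of $S$ solve $F_S$. Maximality follows from (2.3) and (M). Every field that generates $S$ is contained in $F_S$, which gives uniqueness. ∎

**End of the proof of Theorem 2.** The map $S\mapsto F_S$ has values in the stated class and is injective, by Theorem 1(2). A field $F$ in that class generates some $S$ on $C$, by Section 3. Then $F\subset F_S$, and maximality gives equality. ∎

**Proof of Theorem 1(3).** The function $\rho(h)=W(S_h\mu,\mu)$ is continuous and subadditive. Hence
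$$L:=\sup_{h>0}\rho(h)/h=\lim_{h\downarrow0}\rho(h)/h,$$
and $L$ is the Lipschitz constant of the orbit. It is finite if a right derivative exists. By (2.4), it is also finite if $\mu\in\operatorname{dom}F_S$.

Suppose that $L<\infty$. The $\tau$-steps from $\mu$ given by Lemma 7 with $T=S_h$ satisfy $\tau|\Phi_h|\le(\tau-h)|\Phi_h|+hL$, so $|\Phi_h|\le L$. By Lemma 8, $F_S$ contains vectors of norm at most $L$ based within $\tau L$ of $\mu$. Let $\Phi$ be a weak limit of them as $\tau\to0$. Their bases converge strongly, so (2.2) and Lemma 6(b) show that $[\Phi,y]$ is at most the lower limit of their brackets. By Fatou's lemma, $\Phi\in F_S$. Also $\Phi(0)=\mu$ and $|\Phi|\le L$.

We show that $\Phi$ is a right derivative. We may assume $L>0$. The function $g(s)=W(S_s\mu,\Phi(s))$ is $2L$-Lipschitz and vanishes at $0$. By (2.1), $g(s)^2\le2s^2L^2+2s[\Phi,S_s\mu]$. Since $g\ge g(h)/2$ on $[h-g(h)/(4L),h]$, (EVI) gives
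$$\frac{g(h)^3}{16Lh}\le\int_0^h\frac{g(s)^2}s\,ds\le h^2L^2-\rho(h)^2=o(h^2).$$
Thus $g(h)=o(h)$.

Finally, let $\Phi$ be any right derivative and let $\Psi\in F_S$. Divide the (EVI) for $\Psi$ on $[0,h]$ by $2h$, and let $h\downarrow0$. This gives $[\Phi,\Psi(0)]\le-[\Psi,\mu]$. By (M), $\Phi\in F_S$. ∎

## 5. Maximal network dissipative fields

The first lemma plays the role of Kirszbraun's theorem.

**Lemma 10.** Let $F\neq\emptyset$ be network dissipative and let $h>0$. There is a nonexpansive map $T_h:\mathcal P\to\mathcal P$ with
$$W^2(T_hy,\Phi(h))\le W^2(y,\Phi(0))+h^2|\Phi|^2\qquad(y\in\mathcal P,\ \Phi\in F).\tag{5.1}$$

*Proof.* Choose dense sequences $(y_j)$ in $\mathcal P$ and $(\Phi_i)$ in $F\subset\mathcal P_2(H\times H)$. For $i,j,l\le n$, consider the following functions of $z\in\mathcal P^n$:
$$W^2(z_j,\Phi_i(h))-W^2(y_j,\Phi_i(0))-h^2|\Phi_i|^2,\qquad W^2(z_j,z_l)-W^2(y_j,y_l).$$
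They are convex under mixtures. Their combination with weights $a_{ij},b_{jl}\ge0$ has infimum
$$E(\vec\Phi(h))-E(\vec\Phi(0);y_1,\dots,y_n)-h^2Q,$$
which is nonpositive by (2.5).

If every convex combination of finitely many real convex functions has nonpositive infimum, then so does their maximum; this follows from finite-dimensional separation. Hence there is $z^n$ at which all the functions above are at most $1/n$.

For each $j$, the sequence $(z_j^n)_n$ is bounded. Define $T_hy_j$ as its weak limit along a diagonal subsequence. By lower semicontinuity, $T_h$ is nonexpansive and satisfies (5.1) on the chosen dense sets. Extend it by continuity. ∎

The next lemma is the only place where finite dimension is used.

**Lemma 11.** Let $H=\mathbb R^d$ and fix a network. There is $\kappa\ge0$, depending only on the network, such that whenever $\mu_n\rightharpoonup\mu$ with defect $D$,
$$E(\mu_n,\nu_2,\nu_3,\dots)\to E(\mu,\nu_2,\nu_3,\dots)+\kappa D.$$

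*Proof.* Put
$$\kappa=\inf_{\alpha\in\mathbb R^k}\Big\{\sum a_{ij}(\mathbf 1_{i=1}-\alpha_j)^2+\sum b_{jl}(\alpha_j-\alpha_l)^2\Big\}.$$
For the lower bound, choose bounded minimizers $z^n$. Along a subsequence realizing the lower limit, each $z_j^n$ converges weakly with some defect. Apply Lemma 6(b) to every term of the energy. The defect terms sum to at least $\kappa D$.

For the upper bound, use Skorokhod's theorem to take $X_n\sim\mu_n$ and $X\sim\mu$ with $X_n\to X$ almost surely. The event $A_n=\{|X_n-X|>1\}$ has probability $p_n\to0$, and $X_n\mathbf 1_{A_n^c}\to X$ in $L^2$. Conditioning on $A_n^c$ and $A_n$ gives
$$\mu_n=(1-p_n)\sigma_n+p_n\zeta_n,\qquad W(\sigma_n,\mu)\to0,\qquad p_n\|\zeta_n\|^2\to D,$$
where $\zeta_n=\delta_0$ if $p_n=0$. Replacing each $\nu_i$ by $(1-p_n)\nu_i+p_n\delta_0$ changes the energy by $o(1)$. By joint convexity,
$$E(\mu_n,\nu_2,\dots)\le(1-p_n)E(\sigma_n,\nu_2,\dots)+p_nE(\zeta_n,\delta_0,\dots,\delta_0)+o(1).$$
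Testing with $z_j=(x\mapsto\alpha_jx)_\#\zeta_n$ shows that $E(\zeta_n,\delta_0,\dots,\delta_0)\le\kappa\|\zeta_n\|^2$. ∎

**Proof of Theorem 3.** Let $\Psi\in F$ have base $\nu$, and fix $\tau>0$. For $0<h<\tau$, Lemmas 10 and 7 give a $\tau$-step $\Phi_h$ from $\nu$ with
$$T_h\Phi_h(-h)=\Phi_h(0)=:\mu_h.$$
Put $\varepsilon=h/\tau$ and $\rho_h=W(\mu_h,\nu)$.

*Step 1: the inequality in (R).* The function $g(s)=W^2(\mu_h,\Psi(s))-s^2|\Psi|^2$ is concave, with $g(0)=\rho_h^2$. By (5.1), $g(h)\le(1-\varepsilon)^2\rho_h^2$. Hence $g(\tau)\le g(0)+(g(h)-g(0))/\varepsilon\le-(1-\varepsilon)\rho_h^2$, that is,
$$W^2(\mu_h,\Psi(\tau))+(1-\varepsilon)\rho_h^2\le\tau^2|\Psi|^2.$$
So Lemma 6(c) applies as $h\to0$, and gives a $\tau$-step $\Phi$ and a defect $D$. By lower semicontinuity, $\Phi$ satisfies the inequality in (R). By maximality, it remains to show that $F\cup\{\Phi\}$ is network dissipative.

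*Step 2: the network inequality.* Fix a network and vectors in $F\cup\{\Phi\}$. By adding the weights of repeated vectors, we may assume that they are $\Phi,\Phi_2,\dots,\Phi_n$, with $\Phi_2,\dots,\Phi_n\in F$. Let $Q_h$ be $Q$ with $|\Phi|$ replaced by $|\Phi_h|$. The function
$$f_h(s)=E(\Phi_h(s-h),\Phi_2(s),\dots,\Phi_n(s))-s^2Q_h$$
is concave. Applying $T_h$ to every $z_j$ and using Lemma 10 shows that $f_h(h)\le f_h(0)$. By concavity,
$$f_h(s)\le f_h(0)\qquad\text{for all }s\ge h.\tag{5.2}$$

Fix $s>0$ and let $h\to0$. Note that $W(\Phi_h(r-h),\Phi_h(r))\le h|\Phi_h|\to0$ for $r=0,s$. If $\dim H<\infty$, Lemmas 6(c) and 11 give
$$E(\Phi(s),\Phi_2(s),\dots)+\kappa(1+s/\tau)^2D\le E(\Phi(0),\Phi_2(0),\dots)+\kappa D+s^2\limsup Q_h.$$
The defect term on the left is at least the one on the right, so both can be dropped. This proves network dissipativity.

*Step 3: the case $\operatorname{dom}F=\mathcal P$.* Here we show that $D=0$, so that (5.2) passes to the limit by continuity of $E$. Choose $\Theta\in F$ with base $\mu=\Phi(0)$. Let $G_h(s)=W^2(\mu_h,\Theta(s))-s^2|\Theta|^2$. By (5.1) and (2.1),
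$$G_h(h)\le W^2(\Phi_h(-h),\mu)\le G_h(0)-2h[\Phi_h,\mu]+h^2|\Phi_h|^2.$$
By concavity, $(G_h(s)-G_h(0))/s\le-2[\Phi_h,\mu]+h|\Phi_h|^2$ for $s\ge h$. Since $[\Phi,\mu]=0$, Lemma 6 gives $-s|\Theta|^2\le-2D/\tau$ in the limit. Letting $s\downarrow0$ yields $D=0$.

In both cases $F$ satisfies (R), and it generates a semigroup by Theorem 2.

*Step 4: the bijection.* Let $H=\mathbb R^d$. For a contraction semigroup $S$ on $\mathcal P$, Section 4 shows that $F_S$ is densely defined, network dissipative, and maximal even among dissipative fields. It determines $S$.

Conversely, a densely defined maximal network dissipative field $F$ generates some $S$ on $\mathcal P$. Then $F\subset F_S$, so $F=F_S$. The last assertion of the theorem follows by taking a maximal network dissipative extension. ∎

**Proposition 12.** A field $F$ is network dissipative in each of these cases:

(a) $F$ is totally dissipative.

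(b) $F$ is dissipative, and every finite subset of $\operatorname{dom}F$ lies in a retract contained in $\operatorname{dom}F$.

*Proof.* (a) Work on a nonatomic standard probability space $\Omega$. The set $\{(X,V):\operatorname{law}(X,V)\in F\}$ is a law-invariant dissipative operator on $L^2(\Omega;H)$. By [CSS2], it has a law-invariant maximal dissipative extension, whose resolvents are nonexpansive and of the form $X\mapsto j_s(X,\operatorname{law}X)$.

The resolvent with parameter $s>0$ therefore induces a nonexpansive map of $\mathcal P$ that sends $\Phi(-s)$ to $\Phi(0)$ for all $\Phi\in F$. Hence $E(\vec\Phi(0))\le E(\vec\Phi(-s))$. Concavity of $E(\vec\Phi(s))-s^2Q$ now gives $E(\vec\Phi(s))\le E(\vec\Phi(0))+2s^2Q$.

(b) Take a minimizer $z$ for $E(\vec\Phi(0))$. After applying a retraction, we may assume that each $z_j$ is the base of some $\Theta_j\in F$. Use $(\Theta_j(s))_j$ as a competitor for $E(\vec\Phi(s))$, and apply dissipativity to each term. ∎

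**Proof of Corollary 5.** Proposition 12(b) applies to all three domains, using [HZ] for bounded densities. Existence follows from Theorem 3, applied to a maximal network dissipative extension.

For uniqueness, let $\operatorname{dom}F=\mathcal P$ and $F\subset F_S\cap F_{S'}$. Take $\Phi\in F_S$ and $\Phi'\in F_{S'}$, with bases $\mu$ and $\mu'$. Choose a midpoint $z$ of $\mu,\mu'$ and a vector $\Theta\in F$ based at $z$.

Since $z$ minimizes $W^2(\cdot,\mu)+W^2(\cdot,\mu')$, we have $[\Theta,\mu]+[\Theta,\mu']\ge0$. By (2.3), $[\Phi,z]+[\Phi',z]\le0$. The inequality
$$W^2(\Phi(s),\mu')\le2W^2(\Phi(s),z)+2W^2(z,\mu')$$
is an equality at $s=0$, so $[\Phi,\mu']\le2[\Phi,z]$. Likewise $[\Phi',\mu]\le2[\Phi',z]$. Thus $\Phi$ and $\Phi'$ satisfy (2.3). By (M), $F_S=F_{S'}$, and so $S=S'$. ∎

## 6. Proof of Theorem 4

Let $\xi$ be a uniform random sign. In $\mathbb R^2\subset\mathbb R^d$, define $\Phi_i=\operatorname{law}(\xi w_i,\xi v_i)$, where
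$$w_1=(\sqrt3,1),\quad w_2=(0,2),\quad w_3=(-\sqrt3,1),$$
$$v_1=(1,0),\quad v_2=(0,-\sqrt3),\quad v_3=(-1,0).$$
The distance between $\operatorname{law}(\xi w)$ and $\operatorname{law}(\xi w')$ is $\min(|w-w'|,|w+w'|)$. For our three pairs, the minima are attained by $w_1-w_2$, $w_3-w_2$ and $w_1+w_3$. These are orthogonal to $v_1-v_2$, $v_3-v_2$ and $v_1+v_3$, respectively. So $\{\Phi_1,\Phi_2,\Phi_3\}$ is dissipative.

Let $G(y)=\sum_iW^2(y,\Phi_i(0))$. All sums $\pm w_1\pm w_2\pm w_3$ have length at most $4$. Gluing optimal pairs $(Y,X_i)$ therefore gives
$$G(y)=\sum_i\|Y-X_i\|^2\ge\sum_i\|X_i\|^2-\frac13\Big\|\sum_iX_i\Big\|^2\ge12-\frac{16}3=\frac{20}3.$$
Equality holds at $z=\operatorname{law}(\xi w)$ with $w=(0,4/3)$. Since $w\cdot w_i>0$ for each $i$,
$$\sum_i[\Phi_i,z]=\sum_iv_i\cdot(w_i-w)=\frac4{\sqrt3}>0.$$
Suppose a continuous curve from $z$ satisfies (EVI) for these three vectors. By lower semicontinuity of the brackets, $G(y_t)<G(z)$ for small $t>0$, which is impossible. So no field containing $\Phi_1,\Phi_2,\Phi_3$ has a solution from $z$.

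It remains to make the domain dense. Let $U_4,U_5,\dots$ be a countable base of nonempty open subsets of $\mathcal P$. Suppose that $\Phi_1,\dots,\Phi_{n-1}$ form a dissipative field with bases supported in $\{|x|\le r\}$. Choose a finitely supported $\mu\in U_n$ with an atom of mass $p>0$ at a point $x_0$ with $|x_0|>r$. Put
$$\Phi_n=\operatorname{law}(X,V),\qquad X\sim\mu,\qquad V=-Mx_0\mathbf 1_{\{X=x_0\}}.$$
For $i<n$, couple $\Phi_n$ with $\Phi_i=\operatorname{law}(X_i,V_i)$ so that $(X,X_i)$ is optimal. Then
$$\langle V-V_i,X-X_i\rangle\le-Mp|x_0|(|x_0|-r)+|\Phi_i|\,W(\mu,\Phi_i(0)).$$
For large $M$ this is negative for every $i<n$, so the enlarged field is dissipative. By induction we obtain a densely defined dissipative field. Any maximal dissipative extension of it proves the theorem. ∎

**What remains open.** Theorems 1 and 2 hold in every separable Hilbert space. We do not know whether the first assertion of Theorem 3 holds when $\dim H=\infty$ and $\operatorname{dom}F\ne\mathcal P$.
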